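\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\bb}{\mathbb}
\newcommand{\roi}{\mathcal O}
\newcommand{\To}{\longrightarrow}
\newcommand{\CH}{C\!H}
\newcommand{\BS}{B\!S}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\on}{\text{ on }}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\begin{document}
\title{The Bloch--Srinivas conjecture on zero cycles:\\ stable value and counterexamples}
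\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a quasi-projective variety over an algebraically closed field, regular in codimension one. We prove that the Bloch--Srinivas tower of a desingularisation of $X$ stabilises at the Levine--Weibel Chow group $\CH_0(X)$. We then show that the conjectured stable value $F^dK_0(X)$ is incorrect in every dimension $d\ge3$, both for normal quasi-projective varieties over $\bb C$ and for normal projective varieties over number fields. In these examples the error attains the known upper bound $(d-1)!$ on its exponent.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
Fix an integral variety $X$ of dimension $d\ge2$ over a field $k$, and a desingularisation $\pi:X'\to X$ with exceptional fibre $E$. The closed points of $X'\setminus E$ span a subgroup $F^dK_0(X',rE)$ of the $K$-group relative to the $r$-th thickening of $E$, and the smooth closed points of $X$ span a subgroup $F^dK_0(X)$ of $K_0(X)$. The Bloch--Srinivas conjecture was posed for normal surfaces in \cite{Sr} and is stated in general in \cite[Conj.~1.5]{Mo}. It predicts that the tower
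\[F^dK_0(X',E)\longleftarrow F^dK_0(X',2E)\longleftarrow F^dK_0(X',3E)\longleftarrow\cdots\]
becomes constant with value $F^dK_0(X)$. More precisely, M.~Morrow \cite{Mo} deduced from pro cdh-descent that $[x]\mapsto[x]$ defines a homomorphism
\[\BS_r:F^dK_0(X',rE)\To F^dK_0(X)\]
for $r\gg1$, and the conjecture says that $\BS_r$ is eventually an isomorphism.

Surfaces were treated by A.~Krishna and V.~Srinivas \cite{KS}, and isolated singularities by Krishna \cite{Kr06,Kr10} and Morrow. Suppose now that $X$ is quasi-projective and $\codim(X,\pi(E))\ge2$. Morrow \cite[Thm.~0.1]{Mo} proved the conjecture up to $(d-1)!$-torsion. Over an algebraically closed field, with some restrictions in positive characteristic, he also proved it for affine and for projective $X$, and up to a finite group when $X_\sing$ lies in an affine open. His hypothesis of strong resolution of singularities became unnecessary with the work of M.~Kerz, F.~Strunk and G.~Tamme \cite{KST}, and R.~Gupta and Krishna \cite[Thm.~1.8]{GK} completed the affine and projective cases over all algebraically closed fields. For a Chow-theoretic variant over finite fields, see \cite{GhK}.

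In this paper we remove the affine and projective hypotheses, and we disprove the conjecture in general. The positive result is as follows:

\begin{theorem}\label{intro_main}
Let $X$ be an integral, quasi-projective variety of dimension $d\ge2$ over an algebraically closed field $k$ of any characteristic. Let $\pi:X'\to X$ be a desingularisation, and $E\subseteq X'$ a reduced closed subscheme covering the exceptional set, with $\codim(X,\pi(E))\ge2$. Then, for $r\gg1$:
\begin{enumerate}\itemsep0pt
\item there is an isomorphism $\CH_0(X)\cong F^dK_0(X',rE)$ respecting classes of points; in particular, the tower stabilises;
\item $\BS_r$ is surjective with finite kernel, and this kernel can be generated by $\max(m-1,0)$ elements, where $m$ is the number of ends of $X$;
\item $\BS_r$ is an isomorphism if $m\le1$, or if $k=\ol{\bb F}_p$.
\end{enumerate}
\end{theorem}

Here $\CH_0(X)$ is the Levine--Weibel Chow group, and the \emph{ends} of $X$ are the connected components of the boundary in a normal projective compactification of the normalisation of $X$. Projective varieties have no ends and affine varieties have one \cite[II.6.2]{Ha}, so (iii) contains both of these known cases.

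The finite kernel in (ii) can be non-zero, and the bound $(d-1)!$ cannot be improved in any dimension:

\begin{theorem}\label{intro_counter}
Let $d\ge3$. There exist a normal $d$-dimensional variety $X$, a desingularisation $X'\to X$ which is an isomorphism over $X_\reg$ and whose exceptional fibre $E$ is a smooth divisor, and a zero cycle $z$ on $X_\reg$, such that
\[[z]=0\text{ in }K_0(X),\qquad [z]\text{ has order exactly $(d-1)!$ in $K_0(X',rE)$ for all $r\ge1$}.\]
One may take $X$ to be either
\begin{enumerate}\itemsep0pt
\item quasi-projective over $\bb C$; or
\item projective and geometrically integral over a cyclotomic field.
\end{enumerate}
\end{theorem}

Part (ii) shows that the projective case of the conjecture does not descend from algebraically closed fields, contrary to the suggestion in \cite[Rem.~1.13]{Mo}.

The main technical result behind Theorem \ref{intro_main} does not require a desingularisation to exist:

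\begin{theorem}\label{intro_technical}
Let $X$ be an integral, quasi-projective variety of dimension $d\ge2$ over an algebraically closed field, and $Y$ a closed subscheme of codimension $\ge2$ containing $X_\sing$. Then the cycle class map $\CH_0(X)\to K_0(X,rY)$ is injective for $r\gg1$.
\end{theorem}

Taking $Y=\emptyset$, the map $\CH_0(X)\to K_0(X)$ is injective for every smooth, quasi-projective $X$ over such a field. We also obtain the comparison with Chow groups with modulus of \cite[Thms.~0.3 \& 0.4]{Mo} for all quasi-projective varieties; see Corollary \ref{cor_modulus}.

The difference between $K_0(X)$ and $K_0(X,rY)$ comes from the Todd class. A zero cycle which vanishes in $K_0(X)$ is equivalent, on a suitable compactification, to a cycle with rational coefficients on the boundary. One needs to know that its degree on each end is an integer. Riemann--Roch gives this after multiplication by the Todd class, which need not exist in $K_0(X)_{\bb Q}$, but which does act on the tower $\{K_0(X,rY)_{\bb Q}\}_r$ thanks to pro cdh-descent. This argument occupies Section \ref{sec_positive}. The counterexamples are constructed in Section \ref{sec_counter}.

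\subsection*{Notation, conventions, etc.}
Varieties are separated schemes of finite type over a field. A \emph{desingularisation} is a proper birational morphism $\pi:X'\to X$ with $X'$ smooth. Its \emph{exceptional set} is the preimage of the smallest closed subset of $X$ off which $\pi$ is an isomorphism; with the reduced structure, this is the \emph{exceptional fibre}. A closed subscheme \emph{covers} the exceptional set if its support contains it.

If $Y\subseteq X$ is defined by an ideal $\mathcal I$, then $rY$ is defined by $\mathcal I^r$. We use the non-connective $K$-theory of \cite{TT}, and $K(X,Y)$ is the homotopy fibre of $K(X)\to K(Y)$. For a closed subset $Z$ disjoint from $Y$ there is a canonical map $K(X\on Z)\to K(X,Y)$. This defines the class $[x]\in K_0(X,Y)$ of a regular closed point $x\notin Y$.

\section{The stable value over an algebraically closed field}\label{sec_positive}
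In this section we prove Theorems \ref{intro_main} and \ref{intro_technical}.

\subsection{Review of zero cycles and pro cdh-descent}
Let $X$ be an integral, quasi-projective variety of dimension $d\ge2$ over an infinite perfect field $k$, and let $S\supseteq X_\sing$ be a closed subset of codimension $\ge2$. Write $\CH_0(X;S)$ for the group of zero cycles on $X\setminus S$, modulo divisors of rational functions on integral closed curves of $X$ which avoid $S$. The Levine--Weibel Chow group \cite{LW} is $\CH_0(X)=\CH_0(X;X_\sing)$. By a moving lemma, $\CH_0(X;S)\to\CH_0(X)$ is an isomorphism; it follows that $\CH_0(X)$ is unchanged by normalisation. For any closed subscheme $Y$ supported in $S$ there is a cycle class map $\CH_0(X;S)\to K_0(X,Y)$. For these facts see \cite[\S1.1]{Mo}. We put
\[\Lambda(X):=\operatorname{Ker}\big(\CH_0(X)\to K_0(X)\big).\]

\begin{theorem}[Levine, Krishna--Srinivas]\label{thm_known}
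Let $X$ be as above.
\begin{enumerate}\itemsep0pt
\item $\Lambda(X)$ is killed by $(d-1)!$.
\item Suppose that $k$ is algebraically closed and that $X$ is normal and projective. Let $A$ be its Albanese variety, i.e., the target of the universal rational map to an abelian variety. Then $\CH_0(X)_{\deg0}\to A(k)$ is an isomorphism on torsion subgroups.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) goes back to \cite{Le87}; a complete proof over any infinite field is \cite[Thm.~1]{Le26}. Part (ii) is \cite[Thm.~1.6]{KS}.
\end{proof}

We use pro cdh-descent in the way introduced in \cite[Thm.~1.7]{Mo}:

\begin{lemma}\label{lem_descent}
Let $f:\widehat S\to S$ be a proper morphism of varieties which is an isomorphism off a closed subscheme $Y\subseteq S$, and set $\widehat Y=\widehat S\times_SY$. Then $f^*:\{K_0(S,rY)\}_r\to\{K_0(\widehat S,r\widehat Y)\}_r$ is an isomorphism of pro abelian groups. Hence for $r\gg1$ there is a homomorphism
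\[\rho:K_0(\widehat S,r\widehat Y)\To K_0(S)\]
such that $\rho f^*$ and $f^*\rho$ are the canonical maps from relative to absolute $K$-theory. Given finitely many open subsets of $S$, the maps $\rho$ commute with restriction to them for $r\gg1$.
\end{lemma}
\begin{proof}
The first claim is \cite[Thm.~A]{KST}. Compose the inverse isomorphism with $\{K_0(S,rY)\}_r\to K_0(S)$ to get $\rho$. All the asserted identities hold in the pro category, and they concern maps to constant pro groups, so they hold at every sufficiently high level.
\end{proof}

Now let $k$ be algebraically closed and $S$ an integral, projective variety of dimension $d$. The Adams operations give a functorial grading $K_0(S)_{\bb Q}=\bigoplus_{j=0}^dK_0(S)^{(j)}$ \cite{FL}. Write $\beta^{(j)}$ for the components of $\beta$, so that $\ch(\beta^{(j)})=\ch_j(\beta)$, and define
\[\deg\beta:=\int_S\ch(\beta)\cap[S]\in\bb Q.\]
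This number is invariant under pull-back along birational morphisms of projective varieties.

\begin{lemma}\label{lem_weight}
$K_0(S)^{(d)}$ is spanned by the classes of the regular closed points. If $\beta^{(d)}=[w]$ for a zero cycle $w$ with rational coefficients, then $w$ has degree $\deg\beta$.
\end{lemma}
\begin{proof}
The class of a regular point has weight $d$, as one sees on the Koszul complex using Adams operations with supports \cite{GS}, and $\deg[x]=1$. Conversely, every class in $K_0(S)$ is pulled back along a morphism from $S$ to a product $G$ of Grassmannians. The space $K_0(G)^{(d)}$ lies in the span of the classes $[\roi_\Gamma]$, for subvarieties $\Gamma$ of codimension $\ge d$. Translating $\Gamma$ does not alter its class, and by \cite{Kl} the preimage in $S$ of a general translate is a finite subset of $S_\reg$.
\end{proof}

\subsection{Zero cycles on the boundary}\label{subsec_boundary}
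Throughout this subsection $k$ is algebraically closed and $X$ is normal and quasi-projective, of dimension $d\ge2$.

A \emph{compactification} will mean a normal projective variety $\ol X$, containing $X$ as a dense open subset, whose boundary $Z=\ol X\setminus X$ supports an effective Cartier divisor. Let $Z_1,\dots,Z_m$ be the connected components of $Z$. By Zariski's connectedness theorem their preimages under any proper birational morphism are connected, so $m$ depends only on $X$.

A morphism of compactifications $\ol X_1\to\ol X$ is \emph{admissible} if it is an isomorphism over $X\cup\ol X_\reg$. In that case, inclusion and restriction of cycles define maps $\CH_0(\ol X)\to\CH_0(\ol X_1)\to\CH_0(X)$.

The first lemma is a form of N\'eron's smoothening process.

\begin{lemma}\label{lem_smoothing}
Let $C\subseteq\ol X$ be a reduced closed curve such that $C\cap\ol X_\sing$ is a finite subset of $Z$. Then there is an admissible $\ol X_1\to\ol X$ such that the strict transform of $C$ lies in $(\ol X_1)_\reg$.
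\end{lemma}
\begin{proof}
Repeatedly blow up those points of the strict transform of $C$ at which the ambient variety is singular. It suffices to show that this terminates, and then to normalise.

After finitely many steps the curve is regular at the points in question. Let $R$ be the local ring of the ambient variety at one of them, $I$ the ideal of the curve, and $t\in R$ a lift of a uniformiser of $R/I$. After $j$ further steps the local ring $R_j$ is a localisation of $R[I/t^j]$, the ideal $I_j$ of the curve is generated by $I/t^j$, and $R_j/I_j=R/I$.

Since $R_I$ is regular, the $R/I$-module $I/I^2$ has rank $d-1$. So $I=(x_1,\dots,x_{d-1},y_1,\dots,y_s)$, where $t^ey_i\in I^2$ for some $e$ and all $i$. For $j\ge e$ we get $y_i/t^j\in t^{j-e}I_j^2$, so by Nakayama's lemma $I_j$ is generated by the $d-1$ elements $x_i/t^j$. Thus $R_j$ is regular.
\end{proof}

\begin{lemma}\label{lem_connect}
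Suppose given finitely many integral curves in $Z$, each meeting $\ol X_\reg$. Then there are an admissible $\ol X_1\to\ol X$ and connected projective curves $C_1,\dots,C_m\subseteq(\ol X_1)_\reg$, with $C_i$ lying over $Z_i$, whose union contains the strict transforms of the given curves.
\end{lemma}
\begin{proof}
The completed local rings of $\ol X$ are domains, and $Z$ is locally cut out by one equation. By Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}, any two irreducible components of $Z_i$ are therefore joined by a chain of components in which consecutive members share a codimension two point $\eta$ of $\ol X$.

Finitely many such points $\eta$ occur. By \cite{Li}, each $\Spec\roi_{\ol X,\eta}$ is resolved by finitely many normalised blow-ups of singular points. Performing the normalised blow-ups of the closures of these points gives an admissible $\ol X_0\to\ol X$ which is regular at every point over every $\eta$. The fibre over $\eta$ is connected, lies in the boundary, and meets the strict transform of each component of $Z$ through $\eta$. Hence the strict transforms of the components of $Z_i$ all lie generically in one connected component $Z_i^\circ$ of $(\ol X_0)_\reg\setminus X$.

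The variety $Z_i^\circ$ is connected and of pure dimension $d-1\ge1$. So it contains a connected closed curve through the generic points of those given curves which lie in $Z_i$. Apply Lemma \ref{lem_smoothing} to the union of the closures of these $m$ curves.
\end{proof}

Let $a:X\dashrightarrow A$ be the Albanese map. It is defined on the regular locus of every compactification. Choose a proper birational morphism to $\ol X$ on whose source $a$ is everywhere defined, and let $A_i\subseteq A$ be the image of the preimage of $Z_i$. This closed, connected set is independent of the choice. In particular it contains $a(x)$ whenever $x$ is a regular point over $Z_i$ of a compactification dominating $\ol X$. Let $A_\infty\subseteq A$ be the abelian subvariety generated by the sets $A_i-A_i$.

\begin{lemma}\label{lem_albanese}
The compactification $\ol X$ can be chosen so that there are finitely many integral curves in $Z$, each meeting $\ol X_\reg$, such that the images in $A$ of the Jacobians of their normalisations generate $A_\infty$.
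\end{lemma}
\begin{proof}
Start with any $\ol X$, and a normal, proper birational model over it on which $a$ is defined. The preimage of $Z$ is a union of prime divisors. Since the preimage of each $Z_i$ is connected, $A_\infty$ is generated by the differences $a(x)-a(x')$, with $x,x'$ on a common one of these divisors. Here each divisor may be replaced by a dense open subset.

We make each of these divisors appear on a compactification, by Zariski's method. Let $v$ be its valuation, and choose $g_1,\dots,g_{d-1}\in\roi_v$ with algebraically independent residues. Write $g_j=s_j/s_0$ for sections $s_j$ of a line bundle on $\ol X$. Take the normalised blow-up of the ideal generated by $s_0,\dots,s_{d-1}$ and $\mathcal I_Z^e$, where $v(\mathcal I_Z^e)>v(s_0)$. This does not change $X$. All the $g_j$ are regular at the new centre of $v$, which is therefore a divisor.

After doing so for each $v$, the group $A_\infty$ is generated by differences $a(x)-a(x')$, where $x,x'\in\ol X_\reg$ lie on a common irreducible component of $Z$. Each such pair lies on an integral curve in $Z$, and finitely many curves suffice for dimension reasons.
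\end{proof}

From now on fix $\ol X$ as in Lemma \ref{lem_albanese}. Fix also a projective birational morphism $f:\widehat X\to\ol X$, an isomorphism over $\ol X_\reg$, such that $a$ is defined on $\widehat X$ and the tangent bundle of $\ol X_\reg$ extends to a vector bundle $\mathcal T$ on $\widehat X$. For example, take the closure of $\ol X_\reg$ in the product of $A$ with the Nash blow-up of $\ol X$.

The next criterion extends to open varieties Levine's method \cite{Le87} of combining Roitman's theorem with the $K$-theory of the Albanese variety.

\begin{proposition}\label{prop_criterion}
Let $z$ be a zero cycle on $X_\reg$. Suppose that
\begin{enumerate}\itemsep0pt
\item $[z]=\sum_i\alpha_i$ in $K_0(\ol X)$, where $\alpha_i$ comes from $K_0(\ol X\on Z_i)$;
\item $[z]=\sum_i\beta_i$ in $K_0(\ol X)_{\bb Q}$, where $\beta_i$ restricts to zero on $\ol X\setminus Z_i$;
\item $\deg\beta_i$ equals the integer $n_i:=\chi(\widehat X,f^*\alpha_i)$ for each $i$.
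\end{enumerate}
Then $z=0$ in $\CH_0(X)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem_weight} we have $\beta_i^{(d)}=[w_i]$, for a rational zero cycle $w_i$ on $\ol X_\reg$ of degree $n_i$. Moreover $[z]=\sum[w_i]$, and $[w_i]$ vanishes in $K_0(\ol X\setminus Z_i)_{\bb Q}$. By Theorem \ref{thm_known}(i), $z=\sum w_i$ in $\CH_0(\ol X)_{\bb Q}$, and the restriction of $w_i$ to $\ol X\setminus Z_i$ is a rational combination of divisors of functions on closed curves of $\ol X\setminus Z_i$ avoiding the singular locus.

Apply Lemma \ref{lem_smoothing} to the closures of these curves, and subtract from $w_i$ the corresponding divisors on the strict transforms. On the new compactification, $w_i$ is then supported at regular points over $Z_i$. Next apply Lemma \ref{lem_connect}. We reach an admissible $\ol X_1\to\ol X$ and connected projective curves $C_i\subseteq(\ol X_1)_\reg$ over $Z_i$, such that $w_i$ is supported on $C_i$ and $\bigcup C_i$ contains the strict transforms of the curves of Lemma \ref{lem_albanese}.

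Let $J$ be the product of the Jacobians of the normalised components of $\bigcup C_i$. Since $C_i$ is connected, the image of $J(k)\to\CH_0(\ol X_1)$ contains every cycle of degree zero on $C_i$. Since $J(k)$ is divisible, it surjects onto $J(k)\otimes\bb Q$. As the degree $n_i$ is an integer, we may therefore replace $w_i$ by an \emph{integral} cycle of degree $n_i$ on $C_i$ with the same class in $\CH_0(\ol X_1)_{\bb Q}$. Then
\[z':=z-\textstyle\sum_iw_i\]
is a torsion element of $\CH_0(\ol X_1)$.

We claim that its Albanese image $a(z')$ lies in $A_\infty$. The morphism $g:\widehat X\to A/A_\infty$ contracts $f^{-1}(Z_i)$ to a point $b_i$. Pulling back (i) to $\widehat X$ and pushing forward along $g$ gives
\[[g_*z]=\textstyle\sum_in_i[b_i]\quad\text{in }K_0(A/A_\infty).\]
On an abelian variety the $K$-class of a zero cycle determines its sum, because the determinant of the Fourier--Mukai transform sends $[b]$ to the line bundle corresponding to $b$ on the dual variety. So the sum of $g_*z$ is $\sum n_ib_i$. This is also the image of $\sum w_i$, which proves the claim.

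Finally, $J\to A_\infty$ is a surjection of abelian varieties, so it is surjective on torsion points. Choose a torsion point of $J$ mapping to $a(z')$. By Theorem \ref{thm_known}(ii) its image in $\CH_0(\ol X_1)$ is $z'$. Thus $z$ is equivalent on $\ol X_1$ to a cycle on the boundary, and so vanishes in $\CH_0(X)$.
\end{proof}

\subsection{The Bloch--Srinivas tower}
We continue to assume that $k$ is algebraically closed.

\begin{proof}[Proof of Theorem \ref{intro_technical}]
Pulling back to the normalisation and shrinking $Y$, we may assume that $X$ is normal and that $Y=(X_\sing)_\red$. Use the notation of Section \ref{subsec_boundary}, and set $\ol Y=(\ol X_\sing)_\red$ and $\widehat Y=\widehat X\times_{\ol X}\ol Y$. Take $r$ so large that the map
\[\rho:K_0(\widehat X,r\widehat Y)\To K_0(\ol X)\]
of Lemma \ref{lem_descent} exists and commutes with restriction to each $\ol X\setminus Z_i$.

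Let $z$ be a zero cycle on $X_\reg$ with $[z]=0$ in $K_0(X,rY)$. By the localisation sequence,
\[[z]=\textstyle\sum_i\widetilde\alpha_i\quad\text{in }K_0(\ol X,r\ol Y),\]
where $\widetilde\alpha_i$ comes from the relative $K$-group with supports in $Z_i$. The images $\alpha_i\in K_0(\ol X)$ satisfy condition (i) of Proposition \ref{prop_criterion}, and they restrict to zero in $K_0(\ol Y)$.

The Todd class of $\mathcal T$ is a polynomial in the classes $\ch_j(\mathcal T)=\ch([\mathcal T]^{(j)})$. So there is $\theta\in K_0(\widehat X)_{\bb Q}$ of rank one with $\ch(\theta)=\td(\mathcal T)$. Define
\[\beta_i:=\rho(\theta\cdot f^*\widetilde\alpha_i)\in K_0(\ol X)_{\bb Q}.\]
Then $\beta_i$ vanishes on $\ol X\setminus Z_i$. Multiplication by $\theta$ fixes classes of points, so $\sum\beta_i=\rho f^*[z]=[z]$. This is condition (ii).

Since $f^*\beta_i=\theta\cdot f^*\alpha_i$, we have
\[\deg\beta_i=\int\ch(f^*\alpha_i)\td(\mathcal T)\cap[\widehat X].\]
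On the other hand, singular Riemann--Roch \cite[Thm.~18.3]{Fu} gives
\[\chi(\widehat X,f^*\alpha_i)=\int\ch(f^*\alpha_i)\cap\tau(\roi_{\widehat X}).\]
The classes $\tau(\roi_{\widehat X})$ and $\td(\mathcal T)\cap[\widehat X]$ agree on the smooth open set $\widehat X\setminus\widehat Y$, so they differ by a cycle on $\widehat Y$. As $f^*\alpha_i$ restricts to zero in $K_0(\widehat Y)$, the two integrals are equal. This is condition (iii), and we conclude that $z=0$ in $\CH_0(X)$.
\end{proof}

The same criterion controls the absolute cycle class map:

\begin{theorem}\label{thm_finite}
Let $X$ be an integral, quasi-projective $k$-variety of dimension $d\ge2$, regular in codimension one, with $m$ ends. Then $\Lambda(X)$ is finite and can be generated by $\max(m-1,0)$ elements. It is zero if $k=\ol{\bb F}_p$.
\end{theorem}
\begin{proof}
Normalising can only enlarge $\Lambda(X)$, so assume that $X$ is normal. Let $M$ be the group of tuples $(z,\alpha_1,\dots,\alpha_m)$ satisfying condition (i) of Proposition \ref{prop_criterion}. By localisation, $M$ surjects onto $\Lambda(X)$. Consider the homomorphism
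\[\varepsilon:M\To\bb Q^m,\qquad\varepsilon_i=\chi(\widehat X,f^*\alpha_i)-\deg\alpha_i.\]
Its coordinates sum to $\deg z-\deg z=0$. Taking $\beta_i=\alpha_i$ in Proposition \ref{prop_criterion} shows that $\operatorname{Ker}\varepsilon$ maps to zero in $\Lambda(X)$. Hence $\Lambda(X)$ is a quotient of a torsion-free group of rank at most $\max(m-1,0)$, and each of its finitely generated subgroups needs at most that many generators. As $\Lambda(X)$ is killed by $(d-1)!$, the first assertion follows.

Now let $k=\ol{\bb F}_p$, and pick points $x_i\in Z_i\cap\ol X_\reg$. For any element of $M$, the cycle $z-\sum n_ix_i$ has degree zero. By Bertini's theorem it lies on an integral projective curve in $\ol X_\reg$, so it is torsion in $\CH_0(\ol X)$. Thus Proposition \ref{prop_criterion} applies with $\beta_i=n_i[x_i]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_main}]
Set $Y=\pi(E)_\red$, so that $X'\setminus E=X\setminus Y$. The maps $\CH_0(X;Y)\to F^dK_0(X',rE)$ are surjective. Choose $s$ such that $\CH_0(X;Y)\to K_0(X,sY)$ is injective. The thickenings of $E$ and of $X'\times_XY$ are mutually cofinal, so by Lemma \ref{lem_descent} this injection factors through $K_0(X',rE)$ for $r\gg1$. This proves (i). It also identifies $\BS_r$ with the surjection $\CH_0(X)\to F^dK_0(X)$, so (ii) and (iii) follow from Theorem \ref{thm_finite}.
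\end{proof}

\begin{corollary}\label{cor_modulus}
Let $\pi:X'\to X$ be as in Theorem \ref{intro_main}, and let $D$ be an effective Cartier divisor on $X'$ covering the exceptional set, with $\codim(X,\pi(D))\ge2$. Write $\CH_0(X';rD)$ for the Chow group with modulus \cite[Def.~2.1]{Mo}. Then for $r\gg1$ the maps
\[\CH_0(X)\To\CH_0(X';rD)\To F^dK_0(X',rD)\]
are isomorphisms.
\end{corollary}
\begin{proof}
Both maps exist and are surjective by \cite[\S2, Prop.~2.3]{Mo}. Their composite is injective by Theorem \ref{intro_main}(i), applied to $E=D_\red$.
\end{proof}

\section{Counterexamples}\label{sec_counter}
In this section $k$ has characteristic zero, and we set
\[n=d-1\ge2,\qquad\lambda=n!,\qquad N=\lambda^n,\qquad B=\bb P^{n-1}_k.\]
Both examples are families over $B$ of surfaces with two cone singularities. A class in $K_1(B)$, placed along one of the two families of vertices, has a boundary in relative $K_0$ which dies in absolute $K_0$. We will arrange for this boundary to be a non-trivial zero cycle.

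\subsection{A relative double cone}\label{subsec_cone}
Let $V$ be a smooth, projective, geometrically integral variety of dimension $n$, let $q:V\to B$ be a surjective morphism, and let $D$ be an effective, $q$-ample divisor. Put $W=V\setminus D$.

\begin{lemma}\label{lem_cone}
There are a smooth projective $d$-fold $T$, morphisms $p:T\to V$ and $y:T\to\bb P^1$, and a birational $B$-morphism $\pi:T\to\ol X$ to a normal projective variety, with the following properties.
\begin{enumerate}\itemsep0pt
\item $(p,y)$ identifies $p^{-1}(W)$ with $W\times\bb P^1$.
\item $T$ has open subsets $T_0,T_\infty$ which are line bundles over $V$, with $T_0\cap T_\infty=W\times\bb G_m$. Their zero sections $E_0,E_\infty$ are the closures of $W\times\{0\}$ and $W\times\{\infty\}$.
\item $Y:=(\ol X_\sing)_\red$ has preimage $E:=E_0\sqcup E_\infty$, and $\pi$ is an isomorphism off $Y$. The images of $E_0$ and $E_\infty$ are disjoint.
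\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $D$ by a multiple, assume that $q_*\roi(D)$ has generic rank at least $3$ over $q_*\roi_V$. Let $s$ be the canonical section of $\roi(D)$. Take the $\bb P^2$-bundle over $V$ with homogeneous coordinates $x_0,x_\infty\in H^0(\roi(1))$ and $x\in H^0(\roi(1)(-D))$, and in it the conic bundle
\[T^\flat=\{x_0x_\infty=(sx)^2\},\qquad y:=sx/x_0=x_\infty/sx.\]
The opens $T_0=\{x_0\ne0\}$ and $T_\infty=\{x_\infty\neq0\}$ are both isomorphic to $\Spec_V\bigoplus_{j\ge0}\roi(jD)$, and $E=\{x=0\}$. Off the closed set $F=\{x_0=x_\infty=0\}$, which lies over $D$ and misses $E$, the variety $T^\flat$ is smooth and $y$ is a morphism. Properties (i) and (ii) hold for $T^\flat$.

Choose $b,l>0$ with $L=\roi(bD)\otimes q^*\roi(l)$ very ample. The sections
\[x_0^b\,H^0(B,\roi(l)),\qquad x_\infty^b\,H^0(B,\roi(l)),\qquad x^b\,H^0(V,L)\]
have no common zero, and define a $B$-morphism from $T^\flat$ to a projective space over $B$. On $E_0$ and on $E_\infty$ it factors through $q$. The images of $E_0$, $E_\infty$ and $T^\flat\setminus E$ are pairwise disjoint. The fibres in $T^\flat\setminus E$ are finite, since they are proper and lie in fibres of the affine morphism $T^\flat\setminus E\to V$. So the Stein factorisation $T^\flat\to X^\flat$ is an isomorphism off $E$.

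The image of $T_0$ is open and affine over $B$, hence equals the cone $\Spec_B\bigoplus_{j\ge0}q_*\roi(jD)$. At the generic point of the image of $E_0$, this cone has a local ring of dimension $2$ and embedding dimension at least $3$. So it is singular along that image, and the same holds for $E_\infty$.

Finally, by blow-ups with centres over $F$, resolve the singularities of $T^\flat$ and the indeterminacy of $y$. This gives $T$, and the same blow-ups of $X^\flat$ give $\ol X$. It is normal because $\pi_*\roi_T=\roi_{\ol X}$.
\end{proof}

By Lemma \ref{lem_descent} we may fix an integer $r$, \emph{prime to $\lambda$}, and a homomorphism
\[\rho:K_0(T,rE)\To K_0(\ol X)\]
whose composite with $\pi^*:K_0(\ol X,rY)\to K_0(T,rE)$ is the canonical map. In particular $\rho$ is compatible with classes supported on a closed subset of $T$ disjoint from $E$.

For $t\in k^\times$, let $\epsilon_t\in K_1(rE)$ be the unit equal to $t$ on $rE_0$ and to $1$ on $rE_\infty$. Using the boundary map $\partial:K_1(rE)\to K_0(T,rE)$, define a bi-additive pairing
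\[\sigma:K_0(V)\times k^\times\To K_0(T,rE),\qquad\sigma(\alpha,t)=\partial(p^*\alpha\cdot\epsilon_t).\]
Let $\delta_t$ be the divisor of $(y^r-t)/(y^r-1)$ on $\bb P^1$. Its support $|\delta_t|$ lies in $\bb G_m$.

\begin{proposition}\label{prop_sigma}
Let $w\in W(k)$ and $t\in k^\times$.
\begin{enumerate}\itemsep0pt
\item $\rho\,\sigma(q^*\mu,t)=0$ for every $\mu\in K_0(B)$.
\item $\sigma(\alpha,t)$ depends only on $t$ and on the image of $\alpha$ in $K_0(W)$.
\item If $\alpha$ is supported on a complete subvariety $\Gamma\subseteq W$, then $\sigma(\alpha,t)$ is supported on $\Gamma\times|\delta_t|$. Moreover $\sigma([w],t)=\pm[w\times\delta_t]$.
\item Let $Z=\bigcup_i\Gamma_i\times\{y_i\}$ be a finite, possibly empty, union with $\Gamma_i\subseteq W$ complete and $y_i\in k^\times$. Suppose that $j[w\times\delta_t]$ restricts to zero in $K_0(T\setminus Z,E)$, for some $j\in\bb Z$. Then
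\[j\,[w]\cdot t=\textstyle\sum_i\alpha_i\cdot y_i\quad\text{in }K_1(W),\]
for some classes $\alpha_i\in K_0(W)$ supported on $\Gamma_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The element $p^*q^*\mu\cdot\epsilon_t$ is pulled back from $K_1(rY)$, and the composite $K_1(rY)\to K_0(\ol X,rY)\to K_0(\ol X)$ is zero.

(ii) We must show that $\sigma([\mathcal F],t)=0$ for a coherent sheaf $\mathcal F$ supported on $D$. Extend $p^*\mathcal F|_{T_0}$ to a coherent sheaf $\mathcal F'$ on $T$ supported on the closure of $p^{-1}(D)\cap T_0$. This closure misses $T_\infty$. Hence $p^*[\mathcal F]\cdot\epsilon_t$ is the restriction of $[\mathcal F']\cdot t\in K_1(T)$, and its boundary vanishes.

(iii) The function $(y^r-t)/(y^r-1)$ is congruent to $t$ modulo $y^r$ at $0$, and to $1$ modulo $y^{-r}$ at $\infty$. So in $K_0(\bb P^1,r\{0,\infty\})$, which is the relative Picard group (cf.\ \cite[Lem.~2.2]{Mo}), the boundary of the unit $(t,1)$ is $\pm[\delta_t]$, with a sign depending only on conventions. Pulling back along $y$ gives $\sigma(\alpha,t)=\pm p^*\alpha\cdot y^*[\delta_t]$, and both claims follow.

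(iv) Restrict to the pair $(W\times\bb P^1,W\times\{0,\infty\})$, and let $\partial_0$ be the boundary map on $K_1(W\times\{0\})=K_1(W)$. It is injective, since $K_1(W\times\bb P^1)$ has diagonal image in $K_1(W)^2$. The formula in (iii), and its analogue for $r=1$, give
\[[w\times\delta_t]=\pm\partial_0([w]\cdot t),\qquad\alpha\boxtimes[y_i]=\alpha\boxtimes[1]\pm\partial_0(\alpha\cdot y_i).\]
By localisation, $j[w\times\delta_t]=\sum\alpha_i\boxtimes[y_i]$ with $\alpha_i$ supported on $\Gamma_i$. Mapping to $K_0(W\times\bb P^1)$ and pushing forward to $W$ shows that $\sum\alpha_i=0$. The claim now follows from the injectivity of $\partial_0$.
\end{proof}

The factorial enters through the following identity. Put
\[\kappa:=\frac N\lambda\prod_{i=1}^{n-1}(i\lambda-1).\]
The product is prime to $\lambda$, so $\kappa$ has order exactly $\lambda$ in $\bb Z/N$.

\begin{lemma}\label{lem_identity}
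There is a polynomial $P\in v\,\bb Z[v]$ such that
\[P\big(1-(1-u)^\lambda\big)=Nu-\kappa u^n\quad\text{in }\bb Z[u]/(u^{n+1}).\]
\end{lemma}
\begin{proof}
If $v=1-(1-u)^\lambda$, then
\[u=1-(1-v)^{1/\lambda}=\sum_{j\ge1}b_jv^j,\qquad b_j=\frac{\prod_{i=1}^{j-1}(i\lambda-1)}{\lambda^j\,j!}.\]
For $j<n$ the number $Nb_j$ is an integer, since $j!$ divides $\lambda$. Take $P=\sum_{j=1}^{n-1}Nb_jv^j$. Modulo $u^{n+1}$ we have $Nu-P(v)=Nb_n\lambda^nu^n=\kappa u^n$.
\end{proof}

We set $\mu:=P(1-[\roi(1)])\in K_0(B)$. In both examples $W$ will contain the exceptional divisor $e\cong\bb P^{n-1}$ of the blow-up of a rational point, and we will take $u=[\roi_e]=1-[\roi(-e)]$. Then $u^{n+1}=0$, and $u^n=\pm[w]$ for any $w\in e(k)$.

In each case it suffices to find a zero cycle $z$ which vanishes in $K_0(X)$, and such that $j[z]=0$ in $K_0(X',E)$ forces $\lambda\mid j$. Indeed, Theorem \ref{thm_known}(i) then gives $\lambda z=0$ in $\CH_0(X)$, so $z$ has order exactly $\lambda$ relative to every thickening of $E$.

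\subsection{A quasi-projective example over the complex numbers}
We will use the following theorem of M.~P.~Murthy \cite[Cor.~3.4]{Mu}. On a smooth affine complex variety $U$ of dimension $n$, a local complete intersection ideal $I$ of height $n$ with $[\roi_U/I]=0$ in $K_0(U)$ is generated by $n$ elements.

\begin{proof}[Proof of Theorem \ref{intro_counter}(i)]
\emph{Step 1: the data $(V,q,D)$.} Let $C$ be a complex elliptic curve with origin $o$, and let $U=(C\setminus\{o\})^n$. Since $C^n$ carries a non-zero $n$-form, $\CH_0(C^n)_{\bb Q}$ is not supported on a divisor, by the Mumford--Roitman theorem in the form given in \cite{BlSr}. So some point $c=(c_1,\dots,c_n)$ has infinite order in $\CH_0(U)$, and hence in $K_0(U)$.

The class of a point of $U$ is additive in its first coordinate, because $\operatorname{Pic}(C\setminus\{o\})=C(\bb C)$. Therefore $c_1$ is not torsion, and $c':=(-Nc_1,c_2,\dots,c_n)$ is a point of $U\setminus\{c\}$ with
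\[[c']=-N[c].\]
Let $I$ be the ideal cosupported on $\{c,c'\}$ which is maximal at $c'$, and which is generated at $c$ by the $\lambda$-th powers of a regular system of parameters. Then $[\roi_U/I]=N[c]+[c']=0$, so $I=(h_1,\dots,h_n)$ by Murthy's theorem.

Let $W$ be the blow-up of $U$ at $c$ and $c'$, with exceptional divisors $e$ and $e'$. Then $I\roi_W=\roi(-\lambda e-e')$, so the $h_i$ define a morphism
\[q:W\To B,\qquad q^*\roi(1)=\roi(-\lambda e-e').\]
It is finite and surjective on $e$ and on $e'$. Hence $W\to U\times B$ is finite.

Embed $U$ as a closed subvariety of some $\bb A^M$. Normalise, in the function field of $W$, the closure of the image of $W$ in $\bb P^M\times B$. This gives a projective compactification of $W$ over $B$ whose boundary is the support of an effective, relatively ample divisor $D'$, namely the pull-back of the hyperplane at infinity. Resolve it by blow-ups in the boundary to obtain $V$. A large multiple of the pull-back of $D'$, minus a suitable exceptional divisor, is an effective $q$-ample divisor $D$ with $V\setminus D=W$. Let $T$, $\ol X$ and $r$ be as in Section \ref{subsec_cone}.

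\emph{Step 2: the variety $X$.} Choose a countable, algebraically closed subfield $k_0\subset\bb C$ over which $U$ and $c$ are defined, and choose $t\in\bb C\setminus k_0$. Then
\[\gamma:=[c]\cdot t\neq0\quad\text{in }K_1(U)_{\bb Q}.\]
Indeed, over $k_0(t)$ this element has residue $\pm[c]\ne0$ at $t=0$, and extension of the base field is injective on rational $K$-groups, by transfer and specialisation. Define
\[Z=\big(e\times|\delta_{t^N}|\big)\cup\big(e'\times|\delta_t|\big),\qquad X'=T\setminus Z,\qquad X=\ol X\setminus Z.\]
Here $Z$ is a complete subvariety of $T\setminus E=\ol X\setminus Y$. Pick $w\in e(\bb C)$, and let $z$ be the restriction to $X$ of the zero cycle $\kappa\,(w\times\delta_t)$.

\emph{Step 3: $z$ vanishes in $K_0(X)$.} Put $u'=[\roi_{e'}]$. Since $uu'=0$, we have $q^*(1-[\roi(1)])=1-(1-u)^\lambda+u'$ in $K_0(W)$. By Lemma \ref{lem_identity},
\[q^*\mu=Nu\pm\kappa[w]+P(u')\quad\text{in }K_0(W).\]
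By Proposition \ref{prop_sigma}(ii) and (iii), it follows that
\[\sigma(q^*\mu,t)=\sigma(u,t^N)\pm\kappa[w\times\delta_t]+\sigma(P(u'),t),\]
and that the first and last terms on the right are supported on $Z$. Apply $\rho$ and restrict to $X$. By Proposition \ref{prop_sigma}(i) we get $[z]=0$ in $K_0(X)$.

\emph{Step 4: the order of $z$.} Suppose that $j[z]=0$ in $K_0(X',E)$. Apply Proposition \ref{prop_sigma}(iv) and push forward along $W\to U$. This expresses $j\kappa\gamma$ as an integral combination of elements
\[[c]\cdot y_i\ \text{ with }y_i^r\in\{1,t^N\},\qquad[c']\cdot y_i\ \text{ with }y_i^r\in\{1,t\}.\]
In $K_1(U)_{\bb Q}$ each of these equals $0$ or $\pm\frac Nr\gamma$. Hence $N$ divides $j\kappa r$. Since $r$ is prime to $N$, we conclude that $\lambda\mid j$.
\end{proof}

\subsection{A projective example over a number field}
For a projective example we cannot remove $Z$. Instead we take $t$ to be an $N$-th root of unity, which kills the term $Nu$, and we put the remaining exceptional divisors into $D$. The recursive forms below are in the spirit of those used by N.~Mohan Kumar \cite{MK} to construct stably free modules.

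\begin{proof}[Proof of Theorem \ref{intro_counter}(ii)]
Let $\zeta$ be a primitive $N$-th root of unity and $k=\bb Q(\zeta)$. Choose a prime $\ell\equiv1+N$ mod $N^2$ and an embedding $k\subset\bb Q_\ell$, and set $K=\bb Q_\ell(\ell^{1/N})$. This extension is totally ramified of degree $N$, so a unit which is a norm from $K$ is an $N$-th power modulo $\ell$. As $(\ell-1)/N$ is prime to $N$, we have
\begin{equation}\label{eq_norm}
\zeta^i\text{ is a norm from }K\text{ to }\bb Q_\ell\quad\Longrightarrow\quad N\mid i.\tag{\dag}
\end{equation}

\emph{Step 1: a complete intersection.} Consider the forms of degree $\lambda$
\[\varphi_1=x_1^\lambda-\ell x_n^\lambda,\qquad\varphi_i=x_i^\lambda-x_{i-1}x_n^{\lambda-1}\quad(1<i<n),\qquad\varphi_n=x_{n-1}x_n^{\lambda-1}.\]
Their only common zero is the origin $c$, so they define a finite flat map $\varphi:\bb A^n\to\bb A^n$ of degree $N$. On the fibre over $(0,\dots,0,1)$ the function $x_n$ is invertible. Writing $\varpi=1/x_n$, the equations of this fibre become $x_i/x_n=\varpi^{\lambda^{n-i}}$ for $i<n$, and $\varpi^N=\ell$. So over $\bb Q_\ell$ the fibre is $\Spec K$.

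Let $\Omega\subseteq\bb Q_\ell^n$ be the set of points whose fibre is isomorphic to $\Spec K$. It is non-empty, it is open by Krasner's lemma, and it is stable under multiplication by non-zero $\lambda$-th powers. Choose a basis $b_1,\dots,b_n$ of $\bb Q^n$ contained in $\Omega$. Choose sets $S_1,\dots,S_n$, each consisting of $N-1$ powers of $\ell^\lambda$, with the elements of $S_{i+1}$ much smaller $\ell$-adically than those of $S_i$. Then every non-zero vector $\sum s_ib_i$ with $s_i\in S_i\cup\{0\}$ lies in $\Omega$: after dividing by its first non-zero coefficient $s_i$, it is close to $b_i$.

Write $\varphi=\sum\psi_ib_i$, and define forms of degree $N\lambda$ on $\bb P^n$ by
\[h_i=\psi_i\prod_{s\in S_i}(\psi_i-sx_0^\lambda),\qquad i=1,\dots,n.\]
They have no common zero on $x_0=0$. Their zero scheme is the disjoint union of $\varphi^{-1}(0)$, which is supported at $c$, and a finite \'etale scheme $R$. Over $\bb Q_\ell$, the scheme $R$ is a disjoint union of copies of $\Spec K$.

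\emph{Step 2: the data $(V,q,D)$.} Let $V$ be the blow-up of $\bb P^n_k$ at $c$ and $R$, with exceptional divisors $e$ and $D$ respectively, and let $H$ be the pull-back of a hyperplane. The $h_i$ define a morphism
\[q:V\To B,\qquad q^*\roi(1)=\roi(N\lambda H-\lambda e-D).\]
It is finite and surjective on $e$ and on $D$. So $V\to\bb P^n\times B$ is finite, and $H$ is $q$-ample. Modulo $q^*\operatorname{Pic}(B)$ we have
\[D\sim(N-1)\lambda H+\lambda(H-e).\]
Since $H-e$ is base point free, $D$ is $q$-ample. Apply Section \ref{subsec_cone}, and put $X=\ol X$ and $X'=T$. Pick $w\in e(k)$, and let $z=\kappa\,(w\times\delta_\zeta)$.

\emph{Step 3: $z$ vanishes in $K_0(X)$.} For $1\le i\le n$, the integer $\binom{N\lambda}i=\frac{N\lambda}i\binom{N\lambda-1}{i-1}$ is divisible by $N$. Hence $[\roi(N\lambda H)]\equiv1$ modulo $NK_0(V)$. Therefore $q^*(1-[\roi(1)])\equiv1-(1-u)^\lambda$ modulo $NK_0(W)$, and Lemma \ref{lem_identity} gives
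\[q^*\mu\equiv\pm\kappa[w]\mod NK_0(W).\]
The homomorphism $\sigma(-,\zeta)$ is killed by $N$. So $\sigma(q^*\mu,\zeta)=\pm[z]$ by Proposition \ref{prop_sigma}(ii) and (iii), and $[z]=0$ in $K_0(X)$ by Proposition \ref{prop_sigma}(i).

\emph{Step 4: the order of $z$.} Suppose that $j[z]=0$ in $K_0(X',E)$. By Proposition \ref{prop_sigma}(iv) with $Z=\emptyset$, the class $[w]\cdot\zeta^{j\kappa}\in K_1(V)$ vanishes on $W$, so it comes from $K_1(D)$. Push forward to $K_1(k)=k^\times$. Since $D\to\Spec k$ factors through $R$, we find that $\zeta^{j\kappa}$ is the norm of a unit on $R$. In $\bb Q_\ell$ it is therefore a norm from $K$. By (\dag) we have $N\mid j\kappa$, and so $\lambda\mid j$.
\end{proof}

\begin{remark}
Two questions are not settled here. The first is whether the tower $F^dK_0(X',rE)$ always stabilises when $\codim(X,\pi(E))\ge2$ and $k$ is not algebraically closed. The second is the least number of ends of a counterexample over $\bb C$. It is at least two by Theorem \ref{intro_main}, and we have not tried to minimise it.
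\end{remark}

\begin{thebibliography}{99}\itemsep0pt
\bibitem{BlSr} S.~Bloch and V.~Srinivas, Remarks on correspondences and algebraic cycles, \emph{Amer. J. Math.} 105 (1983).
\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{FL} W.~Fulton and S.~Lang, \emph{Riemann--Roch algebra}, Springer, 1985.
\bibitem{GhK} M.~Ghosh and A.~Krishna, Zero-cycles on normal projective varieties, arXiv:2012.11249.
\bibitem{GS} H.~Gillet and C.~Soul\'e, Intersection theory using Adams operations, \emph{Invent. Math.} 90 (1987).
\bibitem{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.
\bibitem{GK} R.~Gupta and A.~Krishna, $K$-theory and 0-cycles on schemes, \emph{J. Algebraic Geom.} 29 (2020); arXiv:1803.00837.
\bibitem{Ha} R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.
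\bibitem{KST} M.~Kerz, F.~Strunk and G.~Tamme, Algebraic $K$-theory and descent for blow-ups, \emph{Invent. Math.} 211 (2018).
\bibitem{Kl} S.~Kleiman, The transversality of a general translate, \emph{Compositio Math.} 28 (1974).
\bibitem{Kr06} A.~Krishna, Zero cycles on a threefold with isolated singularities, \emph{J. Reine Angew. Math.} 594 (2006).
\bibitem{Kr10} A.~Krishna, An Artin--Rees theorem in $K$-theory and applications to zero cycles, \emph{J. Algebraic Geom.} 19 (2010).
\bibitem{KS} A.~Krishna and V.~Srinivas, Zero-cycles and $K$-theory on normal surfaces, \emph{Ann. of Math.} 156 (2002).
\bibitem{Le87} M.~Levine, Zero-cycles and $K$-theory on singular varieties, in \emph{Algebraic geometry, Bowdoin 1985}, Proc. Sympos. Pure Math. 46, 1987.
\bibitem{Le26} M.~Levine, Riemann--Roch for 0-cycles on a singular variety, arXiv:2609.32599.
\bibitem{LW} M.~Levine and C.~Weibel, Zero cycles and complete intersections on singular varieties, \emph{J. Reine Angew. Math.} 359 (1985).
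\bibitem{Li} J.~Lipman, Desingularization of two-dimensional schemes, \emph{Ann. of Math.} 107 (1978).
\bibitem{MK} N.~Mohan Kumar, Stably free modules, \emph{Amer. J. Math.} 107 (1985).
\bibitem{Mo} M.~Morrow, Zero cycles on singular varieties and their desingularisations, \emph{Doc. Math.}, Extra Vol. Merkurjev (2015); arXiv:1404.4649.
\bibitem{Mu} M.~P.~Murthy, Zero cycles and projective modules, \emph{Ann. of Math.} 140 (1994).
\bibitem{Sr} V.~Srinivas, Zero cycles on a singular surface. II, \emph{J. Reine Angew. Math.} 362 (1985).
\bibitem{TT} R.~Thomason and T.~Trobaugh, Higher algebraic $K$-theory of schemes and of derived categories, in \emph{The Grothendieck Festschrift III}, Birkh\"auser, 1990.
\end{thebibliography}
\end{document}
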